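\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{fact}[definition]{Fact}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fr}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\m}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\bG}{\mathbf G}
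\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{subsection}

\title{Orbit-preserving automorphisms of symmetric spaces\\
and the Lapid--Prasad conjecture over $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\tau$ be an involution of a real reductive group $G$. A
representation of $G$ is distinguished if it has a non-zero
$G^\tau$-invariant functional. The Lapid--Prasad conjecture predicts
that the $L$-packet of an irreducible distinguished representation is
stable under $\pi\mapsto\pi^\vee\circ\tau$.

We prove the conjecture for all real reductive symmetric pairs, and show
more precisely that $\pi^\vee\circ\tau$ is conjugate to $\pi$ under the
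adjoint group. Following Kobayashi's method for visible actions, we
construct automorphisms that commute with $\tau$ and fix flat slices
pointwise. We then show that they fix invariant distributions.

No hypothesis is made on the involution, on unitarity, on the
infinitesimal character, or on multiplicities.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $\bG$ be a connected reductive group over $\R$, and $\tau$ an
involution of $\bG$ defined over $\R$. We set $G:=\bG(\R)$ and
$H:=G^\tau$, and write $\g=\h+\q$ for the eigenspace decomposition of
$\tau$. Representations are Casselman--Wallach representations, and
$\pi^\vee$ denotes the contragredient of $\pi$.

\begin{definition}
A representation $\pi$ of $G$ is \textbf{distinguished} if
$\Hom_H(\pi,\C)\ne0$.
\end{definition}

The following is the archimedean case of a conjecture of Lapid, which
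generalizes a conjecture of Prasad \cite{Pra} on Galois pairs. We take
the formulation from \cite[Conjecture~1.2]{Gl}.

\begin{conjecture}[Lapid--Prasad]\label{conj}
If $\pi$ is irreducible and distinguished, then its $L$-packet is stable
under $\rho\mapsto\rho^\vee\circ\tau$.
\end{conjecture}

This was proved by Aizenbud and Lapid \cite{AL} for $(GL(n,\C),U(p,q))$,
and by Kemarsky \cite{Ke} for $(GL(n,\C),GL(n,\R))$. Glazer extended both
results:

\begin{fact}[{\cite[Theorem~1.3]{Gl}}]
If $G$ is a complex group and $H$ is a real form of $G$, then
$\pi^\vee\circ\tau\simeq\pi$ for every irreducible distinguished $\pi$.
\end{fact}

Further cases come from the Gelfand--Kazhdan criterion, which asks that
$g\mapsto\tau(g)^{-1}$ fix all $H$-bi-invariant distributions (see
\cite{AG}). For complex pairs with $G/H$ connected, this has recently
been established by Li, Xiao and Yu \cite{LXY}; see also Ge \cite{Ge}.
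Analogues of the conjecture over finite fields are studied in
\cite{Ka,Da}.

The Gelfand--Kazhdan criterion also forces multiplicity one, so it cannot
cover real pairs in general. It already fails for $SL(2,\R)$ and its
diagonal subgroup, where generic even principal series have two
independent invariant functionals.

Let $\Gad$ be the group of real points of the adjoint group of $\bG$. It
acts on $G$ by automorphisms. Our main result is:

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible distinguished representation of $G$. Then
\[
 \pi^\vee\circ\tau\simeq\pi\circ\Ad(g)\qquad\text{for some }g\in\Gad.
\]
In particular, Conjecture~\ref{conj} holds for every $(\bG,\tau)$.
\end{theorem}

\begin{example}
If $G\to\Gad$ is surjective, then $\pi^\vee\circ\tau\simeq\pi$. This
applies to adjoint groups, to complex groups, to $GL(n,\R)$ and
$GL(n,\mathbb H)$, and to $U(p,q)$ and $SO(p,q)$ with $p\ne q$. For
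instance, if $p\ne q$, then every irreducible representation of $U(p,q)$
distinguished by $U(i,j)\times U(p-i,q-j)$ is self-dual.
\end{example}

The idea of the proof comes from Kobayashi's work \cite{Ko} on visible
actions. For a Hermitian symmetric space $G/K$, he constructs an
involution $\sigma$ that commutes with $\tau$ and fixes pointwise a flat
slice for the $H$-action. Then $\sigma$ preserves each $H$-orbit, and this
imposes a symmetry on invariant kernels.

We carry this idea over from $G/K$ to $G/H$. The slices now come from
Cartan subspaces of $\q$, which need not be conjugate to one another. Let
$C_0$ be the real Chevalley involution of Adams (Fact~\ref{fact:adams}),
let $\Int(\g)$ be the identity component of $\Gad$, and set
$\mathcal C:=\Int(\g)\,C_0$.

\begin{theorem}\label{thm:slice}
For every Cartan subspace $\fa$ of $\q$, there is an automorphism
$\sigma_\fa$ of $\bG$ over $\R$ such that
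\[
 \sigma_\fa\tau=\tau\sigma_\fa,\qquad
 \sigma_\fa|_\fa=\mathrm{id},\qquad
 \tau\sigma_\fa\in\mathcal C.
\]
\end{theorem}

The group $N:=(\Gad)^\tau$ acts on $G/H$, and all the $\sigma_\fa$ lie in
one coset of $N$. In place of holomorphic kernels we have to deal with
distributions:

\begin{theorem}\label{thm:dist}
Every $N$-invariant tempered distribution on $G/H$ is fixed by
$\sigma_\fa$.
\end{theorem}

Section~\ref{sec:2} collects the tools. Theorem~\ref{thm:slice} is proved
in Section~\ref{sec:3} by a reduction to rank one, and
Theorem~\ref{thm:dist} in Section~\ref{sec:4}. In Section~\ref{sec:5} we
deduce Theorem~\ref{thm:main}.

\section{Preliminary results}\label{sec:2}

All distributions below are tempered, unless they occur in
Fact~\ref{fact:nice}.

\subsection{Cartan subspaces and the Chevalley involution}

A \emph{Cartan subspace} $\fa$ is a maximal abelian subspace of $\q$
consisting of semisimple elements. Its centralizer in $\g$ is $\fa+\m$
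with $\m\subset\h$. The roots of $\fa_\C$ in $\g_\C$ form a root system
$\Sigma$, with root spaces $\g_\lambda$. A root is \emph{real} if it is
real-valued, and we then also write $\g_\lambda$ for the real root space.
Some Cartan involution of $\g$ commutes with $\tau$ and stabilizes $\fa$.

A Cartan subalgebra of a real reductive Lie algebra is \emph{fundamental}
if it is maximally compact, or equivalently, if it has no real roots.

\begin{fact}[{\cite[Theorem~1.2, Corollary~1.4, \S3]{Ad}}]\label{fact:adams}
Let $\fr f$ be a fundamental Cartan subalgebra of $\g$.

\noindent\textup{1)} There is an involution $C_0$ of $\bG$ over $\R$ that
is $-1$ on $\fr f$. It satisfies $\pi\circ C_0\simeq\pi^\vee$ for every
irreducible representation $\pi$ of $G$.

\noindent\textup{2)} An automorphism of $\g$ that is trivial on $\fr f$
lies in $\exp(\ad\fr f)$.
\end{fact}

Fundamental Cartan subalgebras are conjugate under $\Int(\g)$. Hence
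$\mathcal C$ is independent of all choices.

\subsection{Descent}

\begin{fact}[{\cite[\S3.1]{AG}}]\label{fact:descent}
Let a reductive group act on a smooth affine variety $\mathbf X$ over
$\R$. Let $L$ be an open subgroup of its real points, and $\chi$ a
character of $L$. Suppose that for each $x\in\mathbf X(\R)$ with closed
orbit, the normal space to the orbit at $x$ has no non-zero
$(L_x,\chi)$-equivariant distribution. Then $\mathbf X(\R)$ has no
non-zero $(L,\chi)$-equivariant distribution.
\end{fact}

\subsection{Distributions on the nilpotent cone}

In this subsection $\g$ is semisimple and $\q\ne0$. Let $Q$ be the
quadratic form on $\q$ given by the Killing form $B$, and $\Box$ its
Laplacian. We call an $\h$-invariant distribution on $\q$ \emph{cuspidal}
if both it and its Fourier transform are supported in the nilpotent cone.
The pair $(\g,\h)$ is \emph{nice} if
$\dim\g_\lambda+\dim\g_{2\lambda}\le2$ for all $\lambda\in\Sigma$.

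\begin{fact}[\cite{Se,LS}]\label{fact:nice}
If $(\g,\h)$ is nice, then an $\h$-invariant eigendistribution of
$S(\q_\C)^\h$ on $\q$ supported in the singular set is zero.
\end{fact}

A cuspidal distribution is killed by a power of the augmentation ideal of
$S(\q_\C)^\h$. If it is non-zero, one of its derivatives is therefore a
non-zero invariant eigendistribution. Thus nice pairs have no non-zero
cuspidal distributions.

\begin{fact}[{\cite[\S1.1]{LXY}}]\label{fact:complex}
Suppose $\g$ is complex, $\tau$ is complex linear, and $\g$ has no proper
non-zero $\tau$-stable ideal. Then every cuspidal distribution is fixed by
every complex linear automorphism of $(\g,\tau)$ that fixes the invariant
polynomials on $\q$.
\end{fact}

A nilpotent $e\in\q$ lies in an $\fsl_2$-triple $(e,h,f)$ with $h\in\h$
and $f\in\q$; for $e=0$ we take the zero triple. Let $-n_1,-n_2,\dots$ be
the eigenvalues of $\ad h$ on the centralizer $\q^f$, and set
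\[
 \delta(e):=\sum_i(n_i+2).
\]
The slice $e+\q^f$ is transversal to the orbits. Hence $\h$-invariant
distributions, viewed as generalized functions, can be restricted to it.
The next lemma is the usual homogeneity argument (cf.\ \cite{Se,AG,LXY}).

\begin{lemma}\label{lem:homog}
Let $\mathcal V\ne0$ be a space of cuspidal distributions stable under
$Q$ and $\Box$. Then there are $\xi\in\mathcal V$,
$e\in\operatorname{supp}\xi$ and integers $k_i\ge0$ such that
\begin{equation}\label{eq:homog}
 \dim\q-\sum_i(k_i+1)(n_i+2)\in2\Z_{\ge0}.
\end{equation}
In particular $\delta(e)\le\dim\q$. If equality holds, then near $e$ the
restriction of $\xi$ to $e+\q^f$ is a non-zero multiple of the Dirac
delta function.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the Euler operator. The operators $\frac12Q$,
$\mathcal E+\frac12\dim\q$, $-\frac12\Box$ form an $\fsl_2$-triple, and
$Q$ and $\Box$ are locally nilpotent on $\mathcal V$. Hence some non-zero
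$\xi\in\mathcal V$ is homogeneous of a degree $d$ with
$d+\frac12\dim\q\in\Z_{\ge0}$.

There are finitely many nilpotent orbits. Take $e$ in an orbit of maximal
dimension in $\operatorname{supp}\xi$. Near $e$, the restriction of $\xi$
to the slice is a non-zero combination of derivatives of the delta
function. The vector field $\mathcal E-\frac12\ad h$ is tangent to the
slice, where it equals $\sum_i(\frac{n_i}2+1)t_i\partial_i$ in linear
coordinates. Thus every derivative $\prod\partial_i^{k_i}$ that occurs
satisfies $2d=-\sum_i(k_i+1)(n_i+2)$.
\end{proof}

\subsection{Gaussian test functions}

The following adapts the Gaussian criterion of \cite[\S3]{LXY} to real
groups.

\begin{lemma}\label{lem:gauss}
Let $W$ be a Euclidean space, $K$ a compact subgroup of $O(W)$, and
$\chi:K\to\{\pm1\}$ a character. Let $\fr s$ be a space of symmetric
operators on $W$, and $I\subset\C[W]$ the ideal generated by the
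quadratic forms $(Zw,w)$, $Z\in\fr s$. Suppose $I$ contains every
$(K,\chi)$-equivariant polynomial. Then every $(K,\chi)$-equivariant
distribution $\xi$ on $W$ that is invariant under $\exp\fr s$ is zero.
\end{lemma}

\begin{proof}
Let $\gamma(w):=e^{-|w|^2/2}$, and let $D_Z$ be the linear vector field
defined by $Z\in\fr s$. For any polynomial $P$, invariance gives
\[
 \xi\bigl((Zw,w)P\gamma\bigr)=\xi\bigl((D_ZP)\gamma\bigr).
\]
We show $\xi(P\gamma)=0$ by induction on $\deg P$. By averaging over $K$,
we may assume that $P$ is homogeneous and $(K,\chi)$-equivariant. Then
$P\in I$, and the above identity lowers the degree by two. The functions
$P\gamma$ are dense in the Schwartz space, so $\xi=0$.
\end{proof}

\section{Automorphisms fixing a slice}\label{sec:3}

To prove Theorem~\ref{thm:slice}, we need $C\in\mathcal C$ that commutes
with $\tau$ and is $-1$ on $\fa$. Then $\sigma_\fa:=\tau C$ has the
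required properties. We first choose a $C$ that is $-1$ on $\fa$, then
measure its failure to commute with $\tau$, and finally correct it.

\subsection{A first choice of $C$}

Let $\fr t$ be a fundamental Cartan subalgebra of $\m$. Then
$\fr j:=\fa+\fr t$ is a $\tau$-stable Cartan subalgebra of $\g$, and no
real root of $\fr j$ vanishes on $\fa$. We order the real roots by their
restrictions to $\fa$. The resulting set $\Pi$ of simple real roots is
stable under $-\tau$. For each $\alpha\in\Pi$, fix a real
$\fsl_2$-triple $(X_\alpha,\alpha^\vee,X_{-\alpha})$.

\begin{lemma}\label{lem:first}
There is $C\in\mathcal C$ with $C|_{\fr j}=-1$ and
$CX_{\pm\alpha}=X_{\mp\alpha}$ for all $\alpha\in\Pi$.
\end{lemma}

\begin{proof}
Let $\g_1$ be the centralizer of the compact part of $\fr j$. Its roots
are the real roots, so $[\g_1,\g_1]$ is split. Hence the stated formulas
define an automorphism $C_1$ of $\g_1$.

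For suitable $c_\alpha>0$, the elements $e:=\sum c_\alpha X_\alpha$ and
$f:=\sum c_\alpha X_{-\alpha}$ belong to a principal $\fsl_2$-triple of
$\g_1$. Then $e-f$ is regular elliptic, so its centralizer $\fr f$ in
$\g_1$ is a fundamental Cartan subalgebra of $\g_1$. It is also
fundamental in $\g$, because $\g_1$ is the centralizer of a compact torus.

We have $C_1(e-f)=-(e-f)$, so $C_1$ stabilizes $\fr f$. Since $C_1$ is a
Chevalley involution, $-C_1|_{\fr f}$ lies in the complex Weyl group of
$\g_1$. It fixes the regular element $e-f$, and therefore
$C_1|_{\fr f}=-1$.

Take $C'\in\mathcal C$ with $C'|_{\fr f}=-1$. It stabilizes $\g_1$. By
Fact~\ref{fact:adams}~(2) for $\g_1$, there is $Y\in\fr f$ such that
$C:=\exp(\ad Y)\,C'$ extends $C_1$.
\end{proof}

\subsection{The defect}

We shall use the following lemma twice.

\begin{lemma}\label{lem:lattice}
Let $s$ be an involutive automorphism of a root system $\Phi$. Then
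$(\Z\Phi)^s$ is generated by the $s$-fixed roots and the elements
$\alpha+s\alpha$, $\alpha\in\Phi$.
\end{lemma}

\begin{proof}
Take a generic $v$ with $sv=-v$, and a base for which $v$ is dominant.
The roots orthogonal to $v$ are the $s$-fixed roots, and they are spanned
by a subset $\Pi_0$ of the base. The other simple roots form a basis of
$\Z\Phi/\Z\Pi_0$. The involution $-s$ preserves the non-negative span of
this basis, so it permutes the basis. Hence an $s$-fixed class is an
integral combination of the classes $\alpha-(-s)\alpha$.
\end{proof}

Let $C$ be as in Lemma~\ref{lem:first}, and set $\sigma:=\tau C$. Since
$C$ is $-1$ on a Cartan subalgebra, $C^2=1$. We call
\[
 \epsilon:=\tau C\tau C^{-1}=\sigma^2
\]
the \emph{defect} of $C$. It is trivial on $\fr j$, so it is a real point
of the corresponding maximal torus of the adjoint group.

We have $\tau(\epsilon)=\epsilon^{-1}$, so $\epsilon$ is killed by all
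$\alpha+\tau\alpha$. It is also killed by the $\tau$-fixed roots, since
these are the roots of $\m$ and $\tau|_\m=\mathrm{id}$. By
Lemma~\ref{lem:lattice}, $\epsilon\in\mathbf A(\R)$, where $\mathbf A$ is
the subtorus of the adjoint group with Lie algebra $\ad\fa$.

The character lattice of $\mathbf A$ is $\Z\Sigma$. A real point of a
torus lies in the identity component if all real characters are positive
on it. Applying Lemma~\ref{lem:lattice} to complex conjugation on
$\Sigma$, we get
\begin{equation}\label{eq:pos}
 \epsilon\in\exp(\ad\fa)\quad\text{if $\lambda(\epsilon)>0$ for all real
 $\lambda\in\Sigma$.}
\end{equation}
These signs play a role like that of the $\epsilon$-families of Oshima and
Sekiguchi \cite{OS} in Kobayashi's proof.

\begin{lemma}\label{lem:sign}
Let $\lambda\in\Sigma$ be real. Suppose some root $\alpha$ of $\fr j$ with
$\alpha|_\fa=\lambda$ is real-valued or imaginary-valued on $\fr t$. Then
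$\lambda(\epsilon)>0$.
\end{lemma}

\begin{proof}
We have $\lambda(\epsilon)=\alpha(\epsilon)$. Let $\beta\in\Pi$ and
$\beta':=-\tau\beta\in\Pi$. There is $c\in\R^\times$ with
$\tau X_{-\beta}=cX_{\beta'}$ and $\tau X_\beta=c^{-1}X_{-\beta'}$. Then
$\sigma X_\beta=cX_{\beta'}$ and $\sigma X_{\beta'}=cX_\beta$, so
$\beta(\epsilon)=c^2>0$. Hence $\alpha(\epsilon)>0$ for every real root
$\alpha$.

Now suppose $\alpha|_{\fr t}$ is imaginary and non-zero. Then
$\sigma\alpha=\bar\alpha$, so $\sigma$ stabilizes the real plane
$\g\cap(\g_\alpha+\g_{\bar\alpha})$. An element of $\fr t$ acts on this
plane as a complex structure, and $\sigma$ is anti-linear for it because
$\sigma|_{\fr t}=-1$. The square of an invertible anti-linear map of $\C$
is positive.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slice}}

Let $\lambda\in\Sigma$ be real and indivisible. The spaces
$\g_{\pm\lambda}$ generate a subalgebra $\g(\lambda)$, which forms a
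symmetric pair of rank one with respect to $\tau$. The algebra $\fr t$
acts on it through a fundamental Cartan subalgebra of the ideal
$\m(\lambda):=\m\cap\g(\lambda)$ of $\m$. The classification in rank one
leaves the following possibilities.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
 & $\g(\lambda)$ & $\m(\lambda)$\\\hline
$2\lambda\notin\Sigma$ & $\so(p+1,q+1)$ & $\so(p,q)$, acting on $\g_\lambda=\R^{p,q}$\\\hline
 & $\fr{su}(p+1,q+1)$ & $\fr u(p,q)$\\
 & $\fr{sp}(p+1,q+1)$ & $\fr{sp}(1)+\fr{sp}(p,q)$\\
$2\lambda\in\Sigma$ & $\fr{sp}(n+2,\R)$ & $\fr{sp}(1,\R)+\fr{sp}(n,\R)$\\
 & a real form of $\fr f_4$ & a real form of $\so_7$\\
 & $\fsl(n+2,\R)$, $n\ge1$ & $\gl(n,\R)$\\\hline
\end{tabular}
\end{center}
In the first row, every weight of $\fr t$ on $\g_\lambda$ is real or
imaginary. In the next four rows, $\m(\lambda)$ has a compact Cartan
subalgebra. So Lemma~\ref{lem:sign} gives $\lambda(\epsilon)>0$, except
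possibly in the last row.

Suppose $d\in\Int(\g)$ centralizes $\fa$. Then $dC\in\mathcal C$ is again
$-1$ on $\fa$, and its defect is
\begin{equation}\label{eq:change}
 \tau(dC)\tau(dC)^{-1}=\tau(d)\,d^{-1}\epsilon.
\end{equation}
In the last row we may assume that $\tau$ exchanges the first and last
basis vectors, and that $\fa\cap\g(\lambda)=\R\diag(1,0,\dots,0,-1)$. Let
$d$ be the image of $\diag(-1,-1,1,\dots,1)\in SL(n+2,\R)$. It centralizes
$\fa$, and
\[
 \tau(d)\,d^{-1}=\diag(-1,1,\dots,1,-1)=(2\lambda)^\vee(-1)\in\mathbf A(\R).
\]
This element is $-1$ on $\lambda$, and $1$ on the roots orthogonal to
$\lambda$. After such corrections, $\epsilon$ is positive on all real
short roots in the components of type $BC$. Its values on the reduced
components have not changed.

In a component of type $BC$, any other real root is a sum of two real
short roots or has the form $\mu+\bar\mu$. So \eqref{eq:pos} gives
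$\epsilon=\exp(2\ad Y)$ with $Y\in\fa$. Taking $d=\exp(\ad Y)$ in
\eqref{eq:change} makes the defect trivial.\qed

\begin{remark}
Suppose $G/K$ is Hermitian and $\tau$ is the Cartan involution. Then
$\sigma_\fa$ is $-1$ on the center of $\fr k$. So it acts
anti-holomorphically on $G/K$ and fixes a maximal flat, as in \cite{Ko}.
\end{remark}

\section{Invariant distributions on $G/H$}\label{sec:4}

\subsection{Reduction to a local statement}\label{subsec:red}

The set $\mathbf X:=\{g\tau(g)^{-1}:g\in\bG\}$ is a smooth closed
subvariety of $\bG$, and $G/H$ is open and closed in $\mathbf X(\R)$.
Automorphisms commuting with $\tau$ act compatibly on both spaces.

A point $x\in\mathbf X$ has a closed $\bG^\tau$-orbit if and only if it is
semisimple. It is then the exponential of an element of a Cartan subspace
of $\q_\C$ (see \cite{Ri}). We write $\g_x=\h_x+\q_x$ for the fixed points
of $\Ad(x)$. The normal space to the orbit at $x$ is $\q_x$, through
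$Y\mapsto x\exp Y$. The Cartan subspaces of $(\q_x)_\C$ are conjugate
under the centralizer of $x$, and hence
\begin{equation}\label{eq:exp}
 x\in\exp\fb_\C\ \text{ and }\ \sigma_\fb(x)=x
 \quad\text{for every Cartan subspace $\fb$ of $\q_x$.}
\end{equation}

\begin{lemma}\label{lem:key}
Suppose $\g$ is semisimple and has no proper non-zero $\tau$-stable ideal.
Let $x\in\exp\fa_\C$ be an element of the simply connected complex group
such that $\Ad(x)\g=\g$. Let $\Gamma_x$ be the group of automorphisms of
$\g$ that commute with $\tau$, are inner in $\g_\C$, and fix $x$. Then
$\sigma_\fa$ fixes every $\Gamma_x$-invariant distribution on $\q_x$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dist} from Lemma~\ref{lem:key}]
We may assume $\sigma_\fa\notin N$. Then
$\widetilde N:=N\cup N\sigma_\fa$ is the group of real points of a
reductive group. Let $\chi$ be its character with kernel $N$. By
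Fact~\ref{fact:descent}, it suffices to show that for semisimple
$x\in\mathbf X(\R)$, every $(\widetilde N_x,\chi)$-equivariant
distribution $\xi$ on $\q_x$ vanishes.

Take a Cartan subspace $\fb$ of $\q_x$, and write $x=\exp Y$ with
$Y\in\fb_\C$. Decompose $\g$ into its center $\fr z$ and minimal
$\tau$-stable semisimple ideals $\g_i$. Let $Y_i$ be the components of
$Y$, and set $x_i:=\exp Y_i$ in the simply connected group of
$(\g_i)_\C$. Then $\prod_i\Gamma_{x_i}\subset N_x$.

The automorphism $\sigma_\fb$ is trivial on $\fr z\cap\q$. Its restriction
to each $\g_i$ satisfies the conditions of Theorem~\ref{thm:slice} for
$\g_i$. By Lemma~\ref{lem:key}, applied after pairing with test functions
in the other variables, each of these restrictions fixes $\xi$. Hence
$\sigma_\fb\xi=\xi$. But $\sigma_\fb\xi=-\xi$ by \eqref{eq:exp}, so
$\xi=0$.
\end{proof}

It remains to prove Lemma~\ref{lem:key}. There is nothing to prove if
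$\q=0$. If $\sigma_\fa$ is inner in $\g_\C$, it belongs to $\Gamma_x$. We
therefore assume that $\q\ne0$ and that $\sigma_\fa$ is outer.

Set $\widetilde\Gamma_x:=\Gamma_x\cup\Gamma_x\sigma_\fa$, and call the
elements of the second coset \emph{odd}. By \eqref{eq:exp}, $\sigma_\fb$
is odd for every Cartan subspace $\fb$ of $\q_x$. A distribution on $\q_x$
is \emph{odd} if it transforms by the sign character of
$\widetilde\Gamma_x/\Gamma_x$. We must show that odd distributions vanish.

The Chevalley involution of a complex simple Lie algebra is outer exactly
in types $A_n$ $(n\ge2)$, $D_{2n+1}$ and $E_6$. Since $\sigma_\fa$ is
outer, Cartan's list of involutions leaves three cases.
\begin{center}
\begin{tabular}{ll}
Case I. & $\g_\C$ is not simple, or $(\g,\h)$ is nice.\\[2pt]
Case II. & $(\g_\C,\h_\C)$ is
 $(\fsl_{p+q},\fr s(\gl_p+\gl_q))$ with $p\ne q$,\\
 & $(\so_{p+q},\so_p+\so_q)$ with $q-p\in2+4\Z_{\ge0}$, or\\
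 & $(\so_{2n},\gl_n)$ with $n$ odd.\\[2pt]
Case III. & $(\g_\C,\h_\C)=(\fr e_6,\so_{10}+\C)$.
\end{tabular}
\end{center}
The pairs $(\fsl_{2p},\fr s(\gl_p+\gl_p))$ and
$(\fr e_6,\fsl_6+\fsl_2)$ are nice, so they belong to Case~I.

\subsection{Two properties of odd distributions}

For fixed $(\g,\tau)$ we argue by induction on $\dim\g_x$. By a
\emph{factor} of $\g_x$ we mean a minimal $\tau$-stable semisimple ideal
on which $\tau$ is non-trivial. Write $\q_x=\fr c+\sum_j\q_j$, where
$\fr c$ is central in $\g_x$ and the $\q_j$ belong to the factors.

The centralizer of $x$ in the simply connected complex group is
connected, and $\sigma_\fa$ fixes $\fa$ pointwise. Hence
$\widetilde\Gamma_x$ is trivial on $\fr c$ and stabilizes each $\q_j$. In
particular, there is no non-zero odd distribution if $\g_x$ has no
factor.

\begin{claim}\label{claim:cusp}
Let $\xi$ be odd. Pairing $\xi$ with a test function in the variables
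other than $\q_j$ gives a cuspidal distribution on $\q_j$.
\end{claim}

\begin{proof}
Let $Y\in\q_x\setminus\fr c$ be semisimple, and set $x':=x\exp(tY)$. For
all but countably many $t\in\R$, the Zariski closure of the group
generated by $x'$ contains both $x$ and $\exp(\R Y)$. For such $t$, the
normal space to the orbit of $Y$ is $\q_{x'}$, and
$\widetilde\Gamma_{x'}$ is the stabilizer of $Y$ in $\widetilde\Gamma_x$.
Moreover $\dim\g_{x'}<\dim\g_x$.

By induction, Fact~\ref{fact:descent} applies to the set where an
invariant polynomial on $\sum\q_j$ without constant term is non-zero. So
$\xi$ is supported in the product of $\fr c$ and the nilpotent cones of
the $\q_j$. The partial Fourier transforms of $\xi$ are also odd, and
therefore have the same property.
\end{proof}

Next, fix a Cartan involution $\theta$ that commutes with $\tau$ and
stabilizes $\fa$. It stabilizes $\g_x$, because
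$\theta\lambda=-\bar\lambda$ for $\lambda\in\Sigma$. Let $\q_x^\pm$ be its
eigenspaces in $\q_x$, and write $Y=Y_++Y_-$ accordingly. Let
$\widetilde K$ consist of the elements of $\widetilde\Gamma_x$ that
commute with $\theta$ on $\q_x$. We call a polynomial on $\q_x$ \emph{odd}
if it transforms by the sign character of $\widetilde K$.

For $\fr s=\ad\h_x^{-\theta}$, the ideal $I$ of Lemma~\ref{lem:gauss} is
generated by the coordinates of $[Y_+,Y_-]$. Thus Lemma~\ref{lem:key}
holds for $x$ as soon as
\begin{equation}\label{eq:odd}
 \text{every odd polynomial on $\q_x$ lies in $I$.}
\end{equation}

\begin{claim}\label{claim:K}
\textup{1)} Every $\gamma\in\widetilde\Gamma_x$ has the form
$k\exp(\ad Z)$ with $k\in\widetilde K$ and $Z\in\h_x^{-\theta}$. If $Y$
and $\gamma Y$ both lie in $\q_x^+$, or both in $\q_x^-$, then
$\gamma Y=kY$.

\noindent\textup{2)} If $[Y_+,Y_-]=0$, then $Y$ is fixed by an odd element
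of $\widetilde K$.
\end{claim}

\begin{proof}
1) The first assertion is the Cartan decomposition of the automorphism
group of $([\g_x,\g_x],\tau)$. For the second, applying $\theta$ gives
$\exp(\ad Z)Y=\exp(-\ad Z)Y$, and hence $[Z,Y]=0$.

2) Some Cartan subspace $\fb$ of $\q_x$ contains $Y_+$ and $Y_-$. Apply
1) to $\sigma_\fb$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key} in Case I}

If $(\g,\h)$ is nice, then so is every factor of $\g_x$. In this case
Claim~\ref{claim:cusp} and Fact~\ref{fact:nice} give the result.

Suppose $\g_\C$ is not simple. If $\tau$ moves the simple ideals of
$\g_\C$, then the pair is nice. Otherwise $\g$ is complex and $\tau$ is
complex linear. Then $\sigma_\fa$ is complex linear and fixes the
invariant polynomials on each $\q_j$, because it fixes $\fa$ pointwise.
By Claim~\ref{claim:cusp} and Fact~\ref{fact:complex}, applied to one
factor at a time, $\sigma_\fa$ fixes every odd distribution. So every odd
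distribution is zero.\qed

\subsection{Proof of Lemma~\ref{lem:key} in Case II}

Let $V$ be the standard module of $\g$ over $\mathbb D=\R$, $\C$ or
$\mathbb H$. Let $\widehat G$ be the corresponding classical group, that
is, $GL(n,\R)$, $GL(n,\mathbb H)$, $U(a,b)$, $O(a,b)$ or $O^*(2n)$. We
have $\tau=\Ad(J)$ with $J\in\operatorname{End}_{\mathbb D}V$ and
$J^2=\pm1$. Under the connected complex group,
\begin{equation}\label{eq:J}
 \text{$J$ is not conjugate to $zJ$ for any scalar $z\ne1$.}
\end{equation}
In the first two families this holds because the eigenspaces of $J$ have
different dimensions. In the third, $J$ and $-J$ have opposite Pfaffians.

We write $x$ also for its image in $\widehat G_\C$. Its complex conjugate
is $zx$ for a scalar $z$. Since $x\in\exp\fa_\C$, the element $Jx$ is
conjugate to $J$, and hence so is its complex conjugate $zJx$. By
\eqref{eq:J} we get $z=1$, that is, $x\in\widehat G$.

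\medskip\noindent
\textbf{Case II-1}: $\widehat G$ is a real orthogonal group and
$\h_\C=\so_p+\so_q$.

The eigenspaces of $J$ in $\ker(x-1)$ have dimensions $k$ and $k+q-p$ for
some $k$. Let $W$ be the larger one. As an $O(W)$-module, $\q_x$ is the
sum of $W^k$ and a trivial module. Since $SO(W_\C)$ is connected, $SO(W)$
maps into $\Gamma_x$.

The joint kernel of $\fa$ in $V$ is a non-degenerate subspace of $W$ of
dimension $q-p$. A reflection in a vector of this subspace fixes $\fa$ and
lies in the outer class of $\sigma_\fa$, so it is odd. It therefore
suffices to show that $W^k$ has no non-zero $(O(W),\det)$-equivariant
distribution when $k<\dim W$. This is known from the theory of the theta
correspondence \cite{Prz}, and we include a proof.

Let $(a,b)$ be the signature of $W$. Write a point of $W^k$ as a matrix
with rows $u_1,\dots,u_a,v_1,\dots,v_b\in\R^k$. We apply
Lemma~\ref{lem:gauss} with $K=O(a)\times O(b)$, so that the ideal is
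generated by the products $(u_i,v_j)$. By the first fundamental theorem,
a $\det$-equivariant polynomial lies in the ideal generated by the
coordinates of
\[
 \omega:=(u_1\wedge\dots\wedge u_a)\otimes(v_1\wedge\dots\wedge v_b).
\]
For $a+b>k$, the contraction
$\bigwedge^a\C^k\otimes\bigwedge^b\C^k\to
\bigwedge^{a-1}\C^k\otimes\bigwedge^{b-1}\C^k$ is injective, by the
Lefschetz decomposition of the exterior algebra. So the coordinates of
$\omega$ are linear combinations of those of its contraction. The latter
lie in the ideal generated by the $(u_i,v_j)$, as required.

\medskip\noindent
\textbf{Case II-2}: the remaining pairs.

Let $\widehat H$ be the centralizer of $J$ and $x$ in $\widehat G$. We
first check that $\Ad(\widehat H)\subset\Gamma_x$. This is clear in type
$A$. In type $D$, it suffices that $\widehat H$ lie in the identity
component of the complex centralizer of $x$. For $\widehat G=O^*(2n)$ this
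holds because $\widehat H$ acts with determinant one on the quaternionic
spaces $\ker(x\pm1)$. For $\h_\C=\gl_n$ it holds because $\widehat H_\C$
is a product of general linear and symplectic groups.

Let $\fb$ be a Cartan subspace of $\q_x$. The element
$\sigma_\fa\sigma_\fb^{-1}\in\Int(\g)$ commutes with $\tau$ and fixes $x$,
so it lies in $\Ad(\widehat H)$ by \eqref{eq:J}. Hence $\sigma_\fa$
preserves every semisimple $\widehat H$-orbit in $\q_x$. So does the odd
element $k\in\widetilde K$ obtained from $\sigma_\fa$ in
Claim~\ref{claim:K}~(1). Set $K:=\widehat H^\theta$. The argument of that
claim shows that $k$ preserves each $K$-orbit in $\q_x^\pm$. Therefore $k$
fixes
\begin{itemize}
\item[(a)] the $K$-invariant polynomials in $Y_+$ alone or in $Y_-$ alone;
\item[(b)] the bihomogeneous components, with respect to $(Y_+,Y_-)$, of
the $\widehat H$-invariant polynomials on $\q_x$.
\end{itemize}
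To prove \eqref{eq:odd}, it suffices to show that (a) and (b) generate
$\C[\q_x]^K$ modulo $I$.

Regard $V$ as a real Euclidean space on which $\theta$ is the inverse
transpose. If $\widehat G$ is an isometry group, let $\eta$ be the
orthogonal operator representing the real part of its form. Let $S$
consist of the standard units of $\mathbb D$, together with $J$, $x$ and,
when present, $\eta$. These are normal operators, and $K$ is their
centralizer in $O(V)$.

Every $K$-invariant polynomial in $Y$ is obtained from an $O(V)$-invariant
polynomial in several matrices by specializing the additional matrices to
$S$. Indeed, all $O(V)$-finite functions on the orbit $O(V)/K$ of $S$ are
restrictions of polynomials. By \cite{Pro}, the algebra $\C[\q_x]^K$ is
therefore generated by traces of words in $Y_+$, $Y_-$ and $S$.

Each element of $S$ commutes or anticommutes with all of $\q_x^+$, and
likewise with all of $\q_x^-$. Modulo $I$, the matrices $Y_+$ and $Y_-$
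commute. So each such trace is congruent to $\pm\tr(s\,Y_+^iY_-^j)$, where
$s$ is a word in $S$. There are three possibilities.
\begin{itemize}
\item If $i=0$ or $j=0$, the trace is of type (a).
\item If $i,j>0$ and $s$ anticommutes with $Y_+$ or with $Y_-$, then by
cyclicity the trace is congruent to its negative. So it lies in $I$.
\item Otherwise $s$ commutes with $\q_x$, hence with $[\q_x,\q_x]$, and
also with $K$. Then $\tr(s\,Y^{i+j})$ is $\widehat H$-invariant. Its
component of bidegree $(i,j)$ is of type (b), and is congruent to
$\binom{i+j}{i}\tr(s\,Y_+^iY_-^j)$.
\end{itemize}
This proves \eqref{eq:odd} and completes Case II.\qed

\subsection{Proof of Lemma~\ref{lem:key} in Case III: first part}

Here $\Sigma$ is of type $BC_2$. The roots $\pm\lambda_i$,
$\pm\lambda_1\pm\lambda_2$ and $\pm2\lambda_i$ have multiplicities $8$,
$6$ and $1$, respectively. The roots of $\g_x$ are those with
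$\lambda(x)=1$. Hence, if $\g_x$ has a factor, one of the following holds
after complexification.
\begin{center}
\begin{tabular}{ll}
III-1. & Some factor is $(\fsl_2,\so_2)$ or $(\so_8,\so_7)$.\\
III-2. & The only factor is $(\so_{10},\so_8+\so_2)$.\\
III-3. & The only factor is $(\fsl_6,\gl_5)$.\\
III-4. & $\g_x=\g$.
\end{tabular}
\end{center}

\noindent\textbf{Case III-1.}
By Claim~\ref{claim:cusp}, it suffices that these factors have no non-zero
cuspidal distributions. The first one is nice. For the second we use
Lemma~\ref{lem:homog}. The left side of \eqref{eq:homog} is negative if
$e=0$, and is the odd number $7-4(k_1+1)$ if $e\ne0$.

\medskip\noindent\textbf{Case III-2.}
We first determine the possible real forms. We have
$(\h_x)_\C=\so_8+\C^2$. Its complement in $\fr e_6$ is a sum of six
$8$-dimensional modules, whose weights under $\C^2$ form a root system of
type $A_2$. The three pairs of opposite weights correspond to the three
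$8$-dimensional representations of $\so_8$.

Complex conjugation preserves the pair that occurs in $\h_\C$ and the pair
that occurs in $(\q_x)_\C$. So it acts on the weights by $1$ or by $-1$.
In the first case all three representations are real, and in the second
they are all self-conjugate. The resulting possibilities are (i)--(iii)
below. We verify \eqref{eq:odd} for each of them, using that an odd
polynomial is invariant under the identity component $K_0$ of
$\widetilde K$.

\smallskip
(i) \emph{The factor is $(\so^*(10),\so^*(8)+\so(2))$.}
Then $K_0$ acts on $\q_x^++\q_x^-=\C^4+\C^4$ as $U(4)\times U(1)$, where
$U(1)$ has opposite weights on the two summands. The invariants are
generated by $|Y_+|^2$, $|Y_-|^2$ and $|[Y_+,Y_-]|^2$. All three are fixed
by $\widetilde K$, so there is no non-zero odd polynomial.

\smallskip
(ii) \emph{$\q_x=\R^{a,b}\otimes\R^2$ with $(a,b)=(8,0)$, $(4,4)$ or
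$(6,2)$.}
The group $\widetilde K$ acts through $O(a)\times O(b)\times O(2)$. Write
$Y=(z,w)\in\C^a+\C^b$, and set $A:=\sum z_i^2$ and $A':=\sum w_j^2$. The
$K_0$-invariants are generated by
\[
 |z|^2,\quad|w|^2,\quad|A|^2,\quad|A'|^2,\quad
 A\overline{A'},\quad\overline AA',
\]
together with $D:=\operatorname{Im}(w_1\bar w_2)$ if $b=2$. Modulo $I$ we
have $z_i\bar w_j\equiv-\bar z_iw_j$. Squaring and summing gives
$A\overline{A'}\equiv\overline AA'$. So $\widetilde K$ fixes the six
displayed generators modulo $I$.

If $b=2$, Claim~\ref{claim:K}~(2) gives an odd element of $\widetilde K$
that fixes a point $(0,w)$ with $D\ne0$. This element fixes $D$. In every
case, some odd element acts trivially on $(\C[\q_x]/I)^{K_0}$, and
\eqref{eq:odd} follows.

\smallskip
(iii) \emph{$\q_x=\R^{a,b}\otimes\R^{1,1}$ with $(a,b)=(8,0)$ or $(4,4)$.}
Write $Y=(u,u')\otimes e_1+(v,v')\otimes e_2$, where $e_1,e_2$ is an
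orthonormal basis of $\R^{1,1}$, $u,v\in\R^a$ and $u',v'\in\R^b$. The
ideal $I$ is generated by $(u,v)+(u',v')$ and the entries of
$u\otimes u'+v\otimes v'$. So $R:=(\C[\q_x]/I)^{K_0}$ is generated by the
four squared norms and $t:=(u,v)$.

If $b=0$, then $t=0$ in $R$. So $R$ is generated by $|Y_\pm|^2$, and
\eqref{eq:odd} holds.

If $a=b=4$, then $\widetilde K$ acts on $R$ through the group
$\{1,r,s,rs\}$ defined as follows. The element $r$ sends $t$ to $-t$ and
fixes the norms. The element $s$ fixes $t$, and exchanges $|u|^2$ with
$|v'|^2$ and $|v|^2$ with $|u'|^2$. Pairing $u\otimes u'+v\otimes v'$ with
$u\otimes v'$ and with $v\otimes u'$ gives
\[
 t\,(|u|^2-|v'|^2)=t\,(|v|^2-|u'|^2)=0\quad\text{in }R.
\]
Hence $s$ acts trivially on $tR$.

Apply Claim~\ref{claim:K}~(2) to $(u,u',v,v')=(w,0,0,0)$ and
$(w,w,w,-w)$ with $w\ne0$. The first point gives an odd element acting on
$R$ as $1$ or $r$. The second gives one acting as $1$ or $s$. The class of
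an odd polynomial is negated by the first element, so it lies in $tR$. It
is then both fixed and negated by the second, so it is zero.

\subsection{Proof of Lemma~\ref{lem:key} in Case III: second part}

In Cases III-3 and III-4, let $\g'=\h'+\q'$ be the unique factor. Since
$\widetilde\Gamma_x$ is trivial on $\fr c$, it suffices to show that the
space $\mathcal V$ of odd distributions on $\q'$ is zero. This space is
stable under $Q$ and $\Box$, and its elements are cuspidal by
Claim~\ref{claim:cusp}. We examine the nilpotent orbits one by one. For
the complex pair of this type, a related analysis is given in \cite{LXY}.

\begin{claim}\label{claim:principal}
Every $\xi\in\mathcal V$ vanishes near every regular nilpotent element $e$
of $\q'$.
\end{claim}

\begin{proof}
Take a triple $(e,h,f)$. We use two results of Kostant and Rallis
\cite{KR}. First, $e+f$ is a regular element of a Cartan subspace $\fb'$
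of $\q'$, and the simple roots take the value $2$ on it. Second, the
invariant polynomials separate the points of $e+\q'^f$.

The root system is $BC_1$ or $BC_2$, which has no diagram automorphism, so
the simple roots are real. Let $\g'_2$ be the sum of the simple root
spaces, and set
\[
 \Omega:=\{E\in\g'_2:[E,\tau E]=e+f\}.
\]
It contains $E_0:=\frac12(h-e+f)$. It is the product, over the simple
roots $\lambda$, of quadrics $B(E_\lambda,\tau E_\lambda)=c_\lambda\ne0$.

Such a quadric is connected unless one index of the signature is $1$. For
the root of multiplicity $8$, the algebra $\m(\lambda)$ is $\fr u(p,4-p)$
or $\gl(4,\R)$, so both indices are even. For the root of multiplicity
$6$, the orthogonal Lie algebra of the form is $[\m,\m]$. We have just
seen that this is $\fr{su}(p,4-p)$ or $\fsl(4,\R)$, so it is not
$\so(5,1)$. Thus $\Omega$ is connected.

Let $\m'$ be the centralizer of $\fb'$ in $\h'$. For $E\in\Omega$,
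$\fsl_2$-theory gives $[\m'+\fb',E]=\g'_2$. Since $\Omega$ has codimension
$\dim\fb'$, the connected group $M'$ with Lie algebra $\m'$ has open
orbits on $\Omega$. Hence $M'$ is transitive on $\Omega$.

The odd element $\sigma_{\fr c+\fb'}$ preserves $\Omega$. Multiplying it
by an element of $M'$, we get an odd element that fixes $\fb'$ pointwise
and fixes $E_0$. It fixes the triple and the invariant polynomials, so it
is the identity on $e+\q'^f$. The restriction of $\xi$ to this slice
therefore vanishes.
\end{proof}

Suppose $\mathcal V\ne0$, and take $\xi$ and $e$ as in
Lemma~\ref{lem:homog}. Then $\delta(e)\le\dim\q'$, and $e$ is not regular
by Claim~\ref{claim:principal}.

\medskip\noindent\textbf{Case III-3.}
Here $\q'_\C=\C^5+(\C^5)^*$, and $e$ lies in one of the two summands. If
$e=0$, then $\delta(e)=20$. Otherwise $\dim\q'^f=5$ and some $n_i$ equals
$2$, so $\delta(e)\ge12$. Both contradict $\delta(e)\le10$.

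\medskip\noindent\textbf{Case III-4.}
Here $\dim\q=32$. The element $x$ is central and is fixed by an outer
automorphism, so $x=1$.

The element $h$ is conjugate to $e+f$, and hence to a dominant element of
$\fa_\C$. So the weighted Dynkin diagram of $e$ has a label $a$ at the
ends of the two long arms, a label $b$ at the end of the short arm, and
zeros elsewhere. The regular case is $(a,b)=(2,2)$. The other
possibilities are listed below, using \cite[\S13.1]{Ca}. We write $\fr r$
for the centralizer of the triple in $\g_\C$. By \cite{KR}, we have
$\dim\q^f=32-\frac12\dim[\g,e]$.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
type of $e$ & $(a,b)$ & $\dim\q^f$ & $\fr r$ & $\delta(e)$\\\hline
$0$ & $(0,0)$ & $32$ & $\fr e_6$ & $64$\\
$A_1$ & $(0,1)$ & $21$ & $\fsl_6$ & $\ge44$\\
$2A_1$ & $(1,0)$ & $16$ & $\so_7+\C$ & $\ge34$\\
$A_2$ & $(0,2)$ & $11$ & $\fsl_3+\fsl_3$ & $\ge36$\\
$A_2+A_1$ & $(1,1)$ & $9$ & $\fsl_3+\C$ & $\ge33$\\
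$2A_2$ & $(2,0)$ & $8$ & $\operatorname{Lie}G_2$ & $\ge32$\\
$A_3$ & $(1,2)$ & $6$ & $\so_5+\C$ & $32$\\\hline
\end{tabular}
\end{center}

The bounds in the last column follow from three observations for $e\ne0$.
\begin{itemize}
\item Some $n_i$ equals $2$, since $f\in\q^f$. This gives the bounds for
$A_1$ and $2A_1$.
\item For odd $n$, the space of lowest weight vectors of weight $-n$ meets
$\q$ in half its dimension. Indeed, $(\ad e)^n$ reverses the sign of
$\tau$, while $B$ pairs highest and lowest weight vectors of the same
sign. For $A_2+A_1$, the weights $1$ and $3$ have multiplicities $14$ and
$6$ in $\g$, and there is no larger odd weight. So four of the $n_i$ equal
$1$ and three equal $3$, and $\delta(e)\ge12+15+4+2$.
\item The number of $i$ with $n_i=0$ is $\dim(\fr r\cap\q_\C)$. The pair
$(\fr r,\fr r^\tau)$ has rank at most one, because $\fr r$ commutes with
$e+f$. So this number is at most $4$ for $A_2$, and is $0$ for $2A_2$. In
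both cases all $n_i$ are even, which gives the stated bounds.
\end{itemize}
Thus $e$ is of type $A_3$ or $2A_2$.

Suppose $e$ is of type $A_3$. Let $T$ span the center of $\fr r$. Then
\[
 \fr e_6=(\so_{10}+\C T)+\C^{16}+(\C^{16})^*,
\]
where $\so_{10}+\C T$ is the centralizer of $T$, and $e$ has Jordan type
$(5,1^5)$ in $\so_{10}$. As $\fr r$-modules, the spaces of lowest weight
vectors of weight $-n$ are as follows: $\fr r$ for $n=0$; a line for $n=2$
and for $n=6$; $\C^5$ for $n=4$; and $\C^4+\C^4$ for $n=3$. The element
$T$ acts on the two copies of $\C^4$ by opposite non-zero scalars, and
kills the other spaces.

The $n_i$ include $2,3,3,3,3$, so $\dim(\fr r\cap\q_\C)\le1$. Moreover
$T\notin\q_\C$, since the centralizer of a non-zero element of $\fa_\C$ has
semisimple part of type $A_3$, $A_5$ or $D_4$. Hence
$\fr r\subset\h_\C$, and $\q_\C^f$ is an $\fr r$-module. It follows that
the last $n_i$ is $6$, that $\delta(e)=32$, and that $T$ has non-zero
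trace on $\q^f_\C$. The delta function on the slice is therefore not
invariant under $\fr r\cap\h$. This contradicts Lemma~\ref{lem:homog}.

Suppose $e$ is of type $2A_2$. Then $\delta(e)=32$, so $\xi$ restricts
near $e$ to a non-zero multiple of the delta function. The centralizer of
the triple in the complex adjoint group is the connected group $G_2$ (see
\cite[\S13.1]{Ca}). Some outer automorphism also fixes the triple, because
the weighted diagram is symmetric.

The group $G_2$ has trivial center and no outer automorphism. Hence
exactly one outer automorphism $\sigma_0$ of $\g_\C$ fixes the triple and
centralizes $G_2$, and $\sigma_0^2=1$. By uniqueness, $\sigma_0$ commutes
with $\tau$ and with complex conjugation. So it is an odd element of
$\widetilde\Gamma_x$. It fixes the delta function on the slice, which
contradicts the oddness of $\xi$.

This completes Case III. Lemma~\ref{lem:key} and Theorem~\ref{thm:dist}
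are now proved.\qed

\section{Applications to representation theory}\label{sec:5}

The first consequence needs only Theorem~\ref{thm:slice}.

\begin{corollary}\label{cor:dual}
For every irreducible representation $\pi$ of $G$,
\[
 \dim\Hom_H(\pi,\C)=\dim\Hom_H(\pi^\vee,\C).
\]
\end{corollary}

\begin{proof}
The automorphism $C:=\tau\sigma_\fa$ stabilizes $H$, and
$\pi\circ C\simeq\pi^\vee$ by Fact~\ref{fact:adams}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1.} Assume first that $\Ad(H)=N$. By Corollary~\ref{cor:dual},
there are non-zero $H$-invariant functionals $\ell$ on $\pi$ and $\ell'$
on $\pi^\vee$. For a Schwartz function $\varphi$ on $G$, the vector
$\pi(\varphi)\ell'$ lies in $\pi$. The formula
\[
 \Theta(\varphi):=\ell\bigl(\pi(\varphi)\ell'\bigr)
\]
defines a non-zero $H$-bi-invariant distribution on $G$.

The distribution $\Theta$ determines $\pi$. Indeed, the kernel of
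$\varphi\mapsto\pi(\varphi)\ell'$ consists of the $\varphi$ whose left
translates are all killed by $\Theta$, and the quotient by this kernel has
the same Harish-Chandra module as $\pi$.

We view $\Theta$ as an $N$-invariant distribution on $G/H$. By
Theorem~\ref{thm:dist}, it is fixed by $\sigma_\fa$. Hence
\[
 \pi\simeq\pi\circ\sigma_\fa\simeq\pi^\vee\circ\tau.
\]

\emph{Step 2.} In general we use the standard device of enlarging the
center $\mathbf Z$ of $\bG$. Let $\mathbf S$ be a maximal torus of $\bG$
over $\R$, and set
$\mathbf T:=(\operatorname{Res}_{\C/\R}\mathbf S_\C)^2$, with $\tau$
exchanging the two factors. Embed $\mathbf Z$ in $\mathbf T$ by
$z\mapsto(z,\tau z)$, and let
\[
 \bG^+:=(\bG\times\mathbf T)/\mathbf Z,
\]
where $\mathbf Z$ is embedded anti-diagonally. This is a connected
reductive group with center $\mathbf T$, and $\tau$ extends to it. We write
$G^+$ and $T$ for the real points, and set $H^+:=(G^+)^\tau$.

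The map $G^+\to\Gad$ is surjective, because $H^1(\R,\mathbf T)=1$. If
$g\in G^+$ maps into $N$, then $z:=g^{-1}\tau(g)\in T$ satisfies
$z\tau(z)=1$. So $z=t\tau(t)^{-1}$ for some $t\in T$, and $gt\in H^+$.
Thus $\Ad(H^+)=N$.

The subgroup $GT$ has finite index in $G^+$. By Clifford theory, $\pi$ is
a direct summand of $\pi^+|_G$ for some irreducible representation $\pi^+$
of $G^+$, and all summands of $\pi^+|_G$ are $G^+$-conjugate.

The abelian group $H^+/H$ acts on $\Hom_H(\pi^+,\C)\ne0$, and a subgroup
of finite index acts by scalars. So there is an eigenvector. Its character
extends from the closed subgroup $H^+/H$ to the abelian Lie group $G^+/G$.
After twisting $\pi^+$ by a character of $G^+/G$, we may therefore assume
that $\pi^+$ is $H^+$-distinguished.

Step 1 now gives $(\pi^+)^\vee\circ\tau\simeq\pi^+$. Hence
$\pi^\vee\circ\tau$ is a summand of $\pi^+|_G$, and so it is isomorphic to
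$\pi\circ\Ad(g)$ for some $g\in\Gad$.

\emph{Step 3.} Automorphisms of $\bG$ over $\R$ permute the $L$-packets of
$G$, and $\Gad$ preserves each packet \cite[\S\S10--11]{Bo}. The
contragredient also permutes the $L$-packets \cite[Theorem~1.3]{AV}. So
$\rho\mapsto\rho^\vee\circ\tau$ maps the packet of $\pi$ onto a packet. By
Step 2, this is the packet of $\pi$.
\end{proof}

\begin{remark}
The subgroup $H$ cannot be replaced by its identity component. For
example, let $\tau$ exchange the factors of $G=\R^\times\times\R^\times$.
The character $1\boxtimes\operatorname{sgn}$ is trivial on the identity
component of $H$, but it is sent to $\operatorname{sgn}\boxtimes1$.
\end{remark}

\begin{remark}
We do not decide whether one can take $g=1$ in Theorem~\ref{thm:main} for
every $G$. Conjecture~\ref{conj} does not require this.
\end{remark}

\begin{remark}
The Gelfand--Kazhdan method needs a symmetry that exchanges two points of
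$G/H$, and over $\R$ this often does not exist. Theorem~\ref{thm:slice}
supplies instead a symmetry that fixes both points, whenever their
relative position is semisimple. It gives no bound on multiplicities, but
it exists for every symmetric pair.
\end{remark}

\end{document}
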